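\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\den}{\mathrm{den}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{$p$-adic Siegel Eisenstein series and Leopoldt's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
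\maketitle

\begin{abstract}
Over an arbitrary totally real field, the coincidence of the $p$-adic Siegel Eisenstein series of even weight $k$ and degree $2k$ with an explicit combination of genus theta series is shown to be equivalent to Leopoldt's conjecture. From the rate of convergence in degree $4$, it is deduced that Leopoldt's conjecture passes from a totally real field to infinitely many of its totally real quadratic extensions.
\end{abstract}

\section{Introduction}

Serre \cite{Se} used $p$-adic limits of Eisenstein series to construct the $p$-adic zeta function of a totally real field. For the Siegel modular group, such limits are sometimes theta series. Nagaoka \cite{Na} found this in weight $1$, and Kikuta and Nagaoka \cite{KiN} in weight $2$ and degree $2$. Katsurada and Nagaoka \cite{KN} identified the limit of weight $2$ and degree $n$ with the genus theta series of a quaternary form of level $p$. Their corrigendum adds the hypothesis that $p$ is regular when $n$ is large. B\"ocherer and Kikuta \cite{BK1,BK2} treated weight $k$ for $p>2k+1$, assuming that $p$ is regular or that $n\le 2k+1$.

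These results concern the field $\QQ$. We ask when the coincidence holds over a totally real field $K$. The answer is that it is another form of Leopoldt's conjecture, the assertion that the $p$-adic regulator of $K$ is non-zero.

Let $p$ be any prime number and $k\ge2$ an even integer. Let $E_\kappa^{(n)}$ be the Siegel Eisenstein series of degree $n$, weight $\kappa$ and level one over $K$. We put
$$
k_m:=k+2(p-1)p^m,\qquad \widetilde E_k^{(n)}:=\lim_{m\to\infty}E_{k_m}^{(n)},
$$
if the $p$-adic limit exists. In \S\,\ref{genus} we define an explicit rational combination $\Theta_k^{(n)}$ of genus theta series of lattices of rank $2k$ and level dividing $p$. For $K=\QQ$ and $k=2$ it is the genus theta series of \cite{KN}. For odd $t\ge3$, let $z_t=L_p(t,\omega^{1-t})$ be the $p$-adic zeta value of $K$ at $t$.

\medskip\noindent
\textbf{Theorem A}\quad{\it The identity $\widetilde E_k^{(n)}=\Theta_k^{(n)}$ always holds for $n<2k$. For $n=2k$ or $2k+1$, it holds if and only if Leopoldt's conjecture is true for $(K,p)$. It holds for all $n$ if and only if, in addition, $z_t\ne0$ for every odd $t\ge3$.}

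\medskip
A single Fourier coefficient detects the conjecture. Suppose that the $p$-adic zeta function of $K$ has order $e-1$ at $s=1$. Then, at a positive definite $T$ of degree $2k$ with square determinant, the Eisenstein coefficients converge to $2^{-e}$ times the theta coefficient.

The coefficients with non-square determinant carry information on quadratic extensions of $K$. For $k=2$ and $n=4$ we show that they cannot all tend to zero too quickly. This gives new cases of Leopoldt's conjecture.

\medskip\noindent
\textbf{Theorem B}\quad{\it If Leopoldt's conjecture is true for $(K,p)$, then it is true for $(K',p)$ for infinitely many totally real quadratic extensions $K'/K$.}

\medskip\noindent
\textbf{Corollary}\quad{\it Let $K$ be a real abelian field and $p$ any prime number.
\begin{itemize}
\item[{\rm(1)}] We have $\widetilde E_k^{(n)}=\Theta_k^{(n)}$ for all $n\le 2k+1$.
\item[{\rm(2)}] There is an infinite tower $K=K_0\subset K_1\subset\cdots$ of totally real quadratic extensions, all satisfying Leopoldt's conjecture at $p$, such that the normal closure of $K_j/K$ has as Galois group a full Sylow $2$-subgroup of the symmetric group of degree $2^j$.
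\end{itemize}}

The Corollary uses Brumer's theorem \cite{Br} for abelian fields. Ferri and Johnston \cite{FJ} obtained infinite families of non-abelian totally real fields satisfying the conjecture, with groups $S_3$ and $D_8$, by means of explicit units. Theorem B needs no description of the units, so it can be iterated. We do not prove Leopoldt's conjecture in general, nor the non-vanishing of $z_t$. Theorem A shows that neither hypothesis can be avoided.

Several ideas come from earlier work. The weights in $\Theta_k^{(n)}$ arise by M\"obius inversion over lattices, as do the primitive Fourier coefficients used in \cite{BK1,BK2}. The local masses of \S\,\ref{local} are modelled on Serre's Euler--Poincar\'e measure \cite{Se2}. The proof of Theorem B rests on Serre's principle \cite{Se} that the non-constant terms of a modular form control its constant term. Modular forms were applied to $p$-adic regulators of real quadratic fields by Ono \cite{On} and Byeon \cite{By}.

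\medskip\noindent
{\sc Notation.}
The field $K$ is totally real of degree $d$, with ring of integers $\fo$, different $\fd$ and discriminant $d_K$. The absolute norm is $N$, and $S$ is the set of primes above $p$. At a finite prime $\fq$ we write $q=N\fq$, choose a prime element $\varpi$, and normalize $|\varpi|=q^{-1}$.

A quadratic form $Q$ has the bilinear form $B(x,y)=Q(x+y)-Q(x)-Q(y)$, and its Gram matrices are those of $B/2$. An $\fo_\fq$-lattice $L$ is \emph{integral} if $Q(L)\subset\fo_\fq$. It is \emph{unimodular} if moreover it equals its dual $L^\#$ with respect to $B$. The binary form $xy$ is denoted by $H$, and $L(a)$ is $L$ with the form $aQ$. For a space $V$ of even dimension $2a$, $\chi_V$ is the character attached to $\sqrt{(-1)^a\det V}$. For a local space $V$ of odd dimension, the Clifford invariant $\eta(V)$ is $1$ if $V$ is split and $-1$ otherwise.

A \emph{global lattice} is a totally positive definite $\fo$-lattice $L$ with $Q(L)\subset\fd^{-1}$. We fix generators $\delta_\fq$ of $\fd\fo_\fq$ and put $L_\fq=(L\otimes\fo_\fq)(\delta_\fq)$, which is integral.

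\section{Siegel Eisenstein series and genus theta series}

\subsection{Siegel modular forms over $K$}
Let $\Lambda_n$ be the set of $T\in\Sym_n(K)$ such that ${}^txTx\in\fd^{-1}$ for all $x\in\fo^n$. The modular forms below are functions on the product of $d$ Siegel upper half spaces, with expansions
$$
G(Z)=\sum_{0\le T\in\Lambda_n}a(G,T)\,{\bf e}(TZ),\qquad
{\bf e}(TZ)=\exp\Big(2\pi i\sum_{v\mid\infty}\mathrm{tr}(T_vZ_v)\Big).
$$
If $T\ge0$ has rank $r$, the quotient $M_T$ of $\fo^n$ by the radical of $T$ is a global lattice of rank $r$. Let $T_\fq$ be a Gram matrix of $(M_T)_\fq$, and put
$$
D_T=d_K^{-r}\prod_\fq|\det 2T_\fq|^{-1}.
$$
For $r=n$ this is $N(\det 2T)$.

For even $r$, let $\chi_T$ be the primitive character of $M_T\otimes K$, and let $f_\fq$ be its conductor exponent. We put $\xi_\fq=\chi_T(\fq)\in\{0,\pm1\}$, $\eta_\fq=1$ and $\fe_\fq=\ord_\fq(\det2T_\fq)-f_\fq$. For odd $r$, we put $\eta_\fq=\eta(T_\fq)$ and $\fe_\fq=\ord_\fq(\frac12\det2T_\fq)$. Hilbert reciprocity gives
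\begin{equation}\label{recip}
\prod_\fq\eta_\fq=(-1)^{dh(h+1)/2}\qquad(r=2h+1).
\end{equation}

\subsection{Local densities and Siegel series}\label{dens}
Let $L$ and $M$ be non-degenerate integral $\fo_\fq$-lattices of ranks $\nu\ge r$. Let $u_1,\dots,u_r$ be a basis of $M$, with Gram matrix $T$. Let $A_l$ be the number of $x\in(L/\varpi^lL)^r$ such that $Q(x_i)\equiv Q(u_i)$ and $B(x_i,x_j)\equiv B(u_i,u_j)$ modulo $\varpi^l$. We put
\begin{align*}
\beta(L,M)&=[L^\#:L]^{-r/2}\lim_{l\to\infty}q^{l(r(r+1)/2-\nu r)}A_l,\\
\rho(L,M)&=|\det2T|^{(r+1-\nu)/2}\beta(L,M).
\end{align*}
Fix an additive character $\psi$ of $K_\fq$ with conductor $\fo_\fq$. Then $\beta(L,M)$ is the density at $T$ of the image of the self-dual measure on $L^r$ under the Gram matrix map. Since $O(H^a)$ is smooth over $\fo_\fq$, counting its points modulo $\varpi$ gives
\begin{equation}\label{rhoH}
\rho(H^a,H^a)=2(1-q^{-a})\prod_{i=1}^{a-1}(1-q^{-2i}).
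\end{equation}

Let $0\le T\in\Lambda_n$ have rank $r$, and put $h=[r/2]$. Its Siegel series is
$$
b_\fq(T,s)=\sum_{R\in\Sym_r(K_\fq)/\Sym_r(\fo_\fq)}\psi(\mathrm{tr}\,T_\fq R)\,\den(R)^{-s},
$$
where $\den(R)=[R\fo_\fq^r+\fo_\fq^r:\fo_\fq^r]$. Put
$$
\gamma_\fq(T,X)=(1-X)\prod_{i=1}^h(1-q^{2i}X^2)\times
\begin{cases}(1-\xi_\fq q^hX)^{-1}&(r\text{ even}),\\ 1&(r\text{ odd}).\end{cases}
$$
We use the following facts (\cite[\S\S\,13--14]{Sh}, \cite[Theorem 4.1]{Ik}; see also \cite[\S\,2]{IK}). There is a polynomial $F_\fq(T,X)\in\ZZ[X]$ of degree $\fe_\fq$ with constant term $1$ such that $b_\fq(T,s)=\gamma_\fq(T,q^{-s})F_\fq(T,q^{-s})$. For integers $a\ge r/2$ we have $b_\fq(T,a)=\beta(H^a,(M_T)_\fq)$. Finally,
\begin{equation}\label{locFE}
F_\fq(T,q^{s-r-1})=\eta_\fq\,q^{\fe_\fq(s-(r+1)/2)}F_\fq(T,q^{-s}).
\end{equation}

\subsection{Siegel Eisenstein series}
For even $\kappa>n+1$ we put
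$$
E_\kappa^{(n)}(Z)=\sum_{(C,D)}N\mathfrak a(C,D)^\kappa\prod_{v\mid\infty}\det(C_vZ_v+D_v)^{-\kappa}.
$$
Here $(C,D)$ runs over the lower halves of elements of $Sp_n(K)$, modulo $GL_n(K)$, and $\mathfrak a(C,D)$ is the fractional ideal generated by the $n\times n$ minors. This is a modular form of weight $\kappa$ for $Sp_n(\fo)$. Put
$$
C_r(\kappa)=d_K^{-r(r+1)/4}\Big(2^r\prod_{i=0}^{r-1}\frac{\pi^{\kappa-i/2}}{\Gamma(\kappa-i/2)}\Big)^d.
$$
For $T$ of rank $r$, the classical formula for the Fourier coefficient is
\begin{equation}\label{Eis0}
a(E_\kappa^{(n)},T)=(-1)^{dr\kappa/2}C_r(\kappa)D_T^{\kappa-(r+1)/2}\prod_\fq b_\fq(T,\kappa).
\end{equation}
See \cite[\S\S\,18--19]{Sh}; the case $r<n$ reduces to degree $r$ by the Siegel operator. Put
$$
Z_\kappa(T)=\frac{2^{d[(r+1)/2]}}{\zeta_K(1-\kappa)\prod_{i=1}^h\zeta_K(1-2\kappa+2i)}\times
\begin{cases}L(1-\kappa+h,\chi_T)&(r\text{ even}),\\ 1&(r\text{ odd}).\end{cases}
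$$

\begin{lemma}
For every even $\kappa>r/2$, we have
\begin{equation}\label{FE}
Z_\kappa(T)=(-1)^{dr\kappa/2}C_r(\kappa)D_T^{\kappa-\frac{r+1}2}
\prod_\fq\eta_\fq\,q^{-\fe_\fq(\kappa-\frac{r+1}2)}\gamma_\fq(T,q^{-\kappa}),
\end{equation}
where the primes are ordered by norm. If $\kappa>n+1$, then
\begin{equation}\label{Eis}
a(E_\kappa^{(n)},T)=Z_\kappa(T)\prod_\fq F_\fq(T,q^{\kappa-r-1}).
\end{equation}
\end{lemma}
\begin{proof}
Let $a\ge1$, and let $\chi$ be a character with $\chi^2=1$, of conductor $\mathfrak f$ and of sign $(-1)^a$ at every real place. Its functional equation is
$$
L(1-a,\chi)=(-1)^{d[a/2]}(d_KN\mathfrak f)^{a-1/2}\big(2(2\pi)^{-a}\Gamma(a)\big)^dL(a,\chi).
$$
Apply this to each factor of $Z_\kappa(T)$. The Euler products give $\prod_\fq\gamma_\fq(T,q^{-\kappa})$. By the duplication formula for $\Gamma$ and the definition of $\fe_\fq$, the other positive factors give $C_r(\kappa)(D_T\prod_\fq q^{-\fe_\fq})^{\kappa-(r+1)/2}$. The sign is $1$ for even $r$ and $(-1)^{d\kappa/2+dh(h+1)/2}$ for odd $r$. By \eqref{recip}, this proves \eqref{FE}. Then \eqref{Eis} follows from \eqref{locFE} and \eqref{Eis0}.
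\end{proof}

\subsection{Genus theta series}\label{genus}
The theta series $\theta^{(n)}(L)$ of a global lattice $L$ has as its $T$-th coefficient the number of isometric embeddings $M_T\to L$. For a genus $\mathcal G$, put
$$
\mathrm{mass}(\mathcal G)=\sum_{L\in\mathcal G}\frac1{\#O(L)},\qquad
\mathrm{genus}\,\Theta^{(n)}(\mathcal G)=\frac1{\mathrm{mass}(\mathcal G)}\sum_{L\in\mathcal G}\frac{\theta^{(n)}(L)}{\#O(L)},
$$
where the sums are over isometry classes.

Suppose that $L\in\mathcal G$ has rank $2k$, with $k$ even, and that $L_\fq\cong H^k$ for all $\fq\notin S$. Then $L\otimes K$ has trivial character. Siegel's main theorem (\cite{Si}, \cite{We}) states that, for $T$ of rank $r<2k$,
\begin{equation}\label{Siegel}
a(\mathrm{genus}\,\Theta^{(n)}(\mathcal G),T)=\epsilon_r\,C_r(k)D_T^{k-(r+1)/2}\prod_\fq\beta(L_\fq,(M_T)_\fq).
\end{equation}
Here $\epsilon_r=1/2$ if $r=2k-1$, and $\epsilon_r=1$ otherwise. His mass formula, combined with the functional equation of $\zeta_K$, is
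\begin{equation}\label{mass}
\mathrm{mass}(\mathcal G)=2^{-dk}\zeta_K(1-k)\prod_{i=1}^{k-1}\zeta_K(1-2i)\prod_{\fp\in S}\frac{\rho(H^k,H^k)}{\rho(L_\fp,L_\fp)}.
\end{equation}

We say that a local lattice has \emph{type} $(j,\sigma)$ if it has the form $U_0\bot U_1(\varpi)$, where $U_0,U_1$ are unimodular of even rank, $U_1$ has rank $2j$, and the reductions of $U_0,U_1$ are both split ($\sigma=1$) or both non-split ($\sigma=-1$). The zero space counts as split. The space spanned by such a lattice is split if $\sigma=1$. If $\sigma=-1$, it is Witt equivalent to the anisotropic quaternary space $\mathcal D$.

Let $\mathcal L_k$ be the finite set of classes of global lattices $L$ of rank $2k$ such that $L_\fq\cong H^k$ for $\fq\notin S$ and $L_\fp$ has some type $(j_\fp,\sigma_\fp)$ for each $\fp\in S$. We define
\begin{gather*}
c(L)=\prod_{\fp\in S}\sigma_\fp(-1)^{j_\fp}N\fp^{\,j_\fp(j_\fp-1)},\\
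\Theta_k^{(n)}=\Big(\sum_{L\in\mathcal L_k}\frac{c(L)\,\theta^{(n)}(L)}{\#O(L)}\Big)\Big/\Big(\sum_{L\in\mathcal L_k}\frac{c(L)}{\#O(L)}\Big).
\end{gather*}
The denominator is non-zero by \eqref{total} below. Since $c(L)$ depends only on the genus, $\Theta_k^{(n)}$ is a rational combination of genus theta series. It is a modular form of weight $k$ for $\Gamma_0^{(n)}(\prod_{\fp\in S}\fp)$.

\subsection{$p$-adic Siegel Eisenstein series}
Put $\vep_m=2(p-1)p^m$, so that $k_m=k+\vep_m$. The identity $\widetilde E_k^{(n)}=G$ means that $a(E_{k_m}^{(n)},T)\to a(G,T)$ in $\QQ_p$, uniformly in $T$.

A star on a zeta function or $L$-function indicates that the Euler factors at $S$ are removed. Let $\omega$ be the Teichm\"uller character composed with the norm. Let $t\in\ZZ$, and let $\chi$ be a character with $\chi^2=1$ and with sign $(-1)^{1-t}$ at every real place. By Deligne and Ribet \cite{DR}, there is a $p$-adic $L$-function $L_p(s,\chi\omega^{1-t})$ with the following properties.
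\begin{itemize}
\item It is analytic on $\ZZ_p$, except for at most a simple pole at $s=1$ when $\chi\omega^{1-t}=1$.
\item Its value at an integer $s\le0$ with $s\equiv t\pmod{2(p-1)}$ is $L^*(s,\chi)$.
\item For a prime $\fl\notin S$ at which $\chi$ is unramified, its product with the factor $1-\chi\omega^{1-t}(\fl)\langle N\fl\rangle^{1-s}$ is an Iwasawa function with coefficients in $\ZZ_p$. Here $\langle N\fl\rangle=N\fl/\omega(\fl)$.
\end{itemize}
We put
$$
e=1+\ord_{s=1}L_p(s,1)\ge0,\qquad z_t=L_p(t,\omega^{1-t})\quad(t=3,5,\dots).
$$
By Colmez's residue formula \cite{Co}, \emph{Leopoldt's conjecture for $(K,p)$ is equivalent to $e=0$}.

\begin{lemma}\label{unif}
For each $t\in\ZZ$ there is a constant $c_t$ with the following property. For all $m\ge c_t$ and all $\chi$ as above with $(t,\chi)\ne(1,1)$,
$$
L_p(t,\chi\omega^{1-t})\in p^{-c_t}\ZZ_p,\qquad
L(t-\vep_m,\chi)-L_p(t,\chi\omega^{1-t})\in p^{m-c_t}\ZZ_p.
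$$
\end{lemma}
\begin{proof}
The values of an Iwasawa function at $t$ and $t-\vep_m$ are congruent modulo $p^m$. For large $m$, the Euler factors of $L(t-\vep_m,\chi)$ at $S$ are congruent to $1$ modulo $p^m$. It therefore suffices to choose $\fl$ so that $\ord_p(1-\chi(\fl)N\fl^{1-t})$ is bounded independently of $\chi$.

If $t=1$, take $\fl$ with $\chi(\fl)=-1$. If $t\ne1$, fix $\fl_0\notin S$ and $a$ with $N\fl_0^{2(1-t)}\not\equiv1\pmod{p^a}$. Then take any $\fl$ at which $\chi$ is unramified and for which $N\fl\equiv N\fl_0\pmod{p^a}$.
\end{proof}

\section{Main result}

\subsection{Statement of the main theorem}
The following theorem contains Theorem A.

\begin{theorem}\label{main}
Let $K$ be a totally real field, $p$ a prime number and $k\ge2$ even.
\begin{itemize}
\item[{\rm(1)}] If $n<2k$, then $\widetilde E_k^{(n)}=\Theta_k^{(n)}$.
\item[{\rm(2)}] If $T\in\Lambda_{2k}$ is totally positive definite and $\det T$ is a square in $K$, then
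$$
\lim_{m\to\infty}a(E_{k_m}^{(2k)},T)=2^{-e}\,a(\Theta_k^{(2k)},T).
$$
The right-hand side is non-zero for some such $T$.
\item[{\rm(3)}] Let $n=2k$ or $2k+1$. Then $\widetilde E_k^{(n)}=\Theta_k^{(n)}$ if and only if Leopoldt's conjecture holds for $(K,p)$.
\item[{\rm(4)}] Let $n=2k+t$ with $t\ge3$ odd. Then $\widetilde E_k^{(n)}=\Theta_k^{(n)}$ if and only if Leopoldt's conjecture holds for $(K,p)$ and $z_3z_5\cdots z_t\ne0$.
\end{itemize}
\end{theorem}

\subsection{Local masses}\label{local}
In this subsection we work over one completion $K_\fp$, which may be dyadic. All lattices are integral and of full rank in a non-degenerate space. We define integers $c(L)$ by requiring that
\begin{equation}\label{cdef}
\sum_{L'\supset L}c(L')=1\qquad\text{for every }L.
\end{equation}
The next lemma shows that these are the local factors of the weights in \S\,\ref{genus}.

\begin{lemma}\label{cval}
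A space $V$ contains only finitely many classes of lattices with $c(L)\ne0$. Suppose that $\dim V$ is even and $\chi_V=1$. Then $c(L)=\sigma(-1)^jq^{j(j-1)}$ if $L$ has type $(j,\sigma)$, and $c(L)=0$ if $L$ has no type.
\end{lemma}
\begin{proof}
Put $L^\circ=\{x\in L\mid B(x,L)\subset\fp,\ Q(x)\in\fp\}$. Then $Q$ induces a quadratic form on $L/L^\circ$, and $\varpi^{-1}Q$ induces one on $L^\circ/\varpi L$. The integral lattices between $L$ and $\varpi^{-1}L$ correspond to the totally singular subspaces $W$ of $L^\circ/\varpi L$. M\"obius inversion gives
\begin{equation}\label{mob}
c(L)=\sum_W(-1)^{\dim W}q^{\binom{\dim W}2}.
\end{equation}
Suppose that the bilinear radical of $L^\circ/\varpi L$ contains a singular line $W_0$. Then $W+W_0$ is totally singular whenever $W$ is. The terms with a given $W+W_0$ add up to zero by Weisner's theorem \cite[Corollary 3.9.3]{St}, so $c(L)=0$.

Now assume $c(L)\ne0$. The bilinear radicals of both residue forms are then anisotropic. They are zero for odd $q$, and have dimension at most one for even $q$. Splitting off the non-degenerate parts, we get
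$$
L=U_0\bot U_1(\varpi)\bot L_2
$$
with $U_0,U_1$ unimodular. If $L_2\ne0$, then $q$ is even and $L_2$ is one of the forms
$$
ux^2,\qquad \varpi ux^2,\qquad ux^2+\varpi bxy+\varpi u'y^2
$$
with units $u,u'$ and $b\in\fo_\fp$. The last is a unit multiple of the norm form of the ring of integers of a ramified quadratic extension. This proves the finiteness.

If $\dim V$ is even and $\chi_V=1$, the discriminant forces $L_2=0$ and shows that $L$ has a type $(j,\sigma)$. By \eqref{mob}, $-c(L)$ is then the reduced Euler characteristic of the poset of non-zero totally singular subspaces of $U_1/\varpi U_1$. Let $i$ be the Witt index of this space, so that $i=j$ if $\sigma=1$ and $i=j-1$ if $\sigma=-1$. By the Solomon--Tits theorem \cite{So}, the poset has the homology of a bouquet of $q^{j(j-1)}$ spheres of dimension $i-1$. This gives the formula.
\end{proof}

We define the \emph{local mass} of $V$ by
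$$
\mu(V)=\sum_L\frac{c(L)}{\rho(L,L)},
$$
where $L$ runs over the classes of lattices in $V$.

\begin{lemma}\label{unfold}
Let $M$ be a lattice in a space $U$ with $\dim U<\dim V$. Then
$$
\sum_L\frac{c(L)\rho(L,M)}{\rho(L,L)}=
\begin{cases}\mu(V')&\text{if }V\cong U\bot V',\\ 0&\text{if $U$ does not embed in $V$.}\end{cases}
$$
\end{lemma}
\begin{proof}
We may assume $V=U\bot V'$. The set of isometric embeddings $U\to V$ is a fibre of the Gram matrix map. Give it the fibre measure multiplied by $|\det2T|^{(r+1-\nu)/2}$, in the notation of \S\,\ref{dens}. This measure is $O(V)$-invariant and independent of the basis of $U$. The set of embeddings taking $M$ into $L$ has volume $\rho(L,M)$. In particular, each orthogonal group receives a Haar measure with $\vol\,O(L)=\rho(L,L)$.

The measure on $O(V)/O(V')$ is the quotient of these Haar measures. To see this, choose a basis of $V$ with Gram matrix $T\bot T'$, and fix the images of its first $r$ vectors. The orthogonality conditions on the other $\nu-r$ images contribute the Jacobian $|\det2T|^{-(\nu-r)/2}$. Multiplying by $|\det2T\cdot\det2T'|^{1/2}$ gives the normalizing factors for $O(V)/O(V')$ and for $O(V')$.

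Now decompose the embeddings into $O(L)$-orbits. The sum in the lemma becomes
$$
\sum_{L_1}\frac{c(L_1)}{\vol(O(V')\cap O(L_1))},
$$
taken over the $O(V')$-orbits of lattices $L_1\supset M$ in $V$. Collecting terms according to $L'=L_1\cap V'$, we obtain a sum over the classes in $V'$:
$$
\sum_{L'}\frac{c'(L')}{\rho(L',L')},\qquad c'(L')=\sum_{L_1\supset M,\ L_1\cap V'=L'}c(L_1).
$$
For every $L'$ we have
$$
\sum_{L''\supset L'}c'(L'')=\sum_{L_1\supset M\bot L'}c(L_1)=1.
$$
Thus $c'$ satisfies \eqref{cdef}, and so $c'=c$.
\end{proof}

Let $\chi$ be a character of $K_\fp^\times$ with $\chi^2=1$ and conductor exponent $f$. Put $\xi=\chi(\varpi)$ if $f=0$, and $\xi=0$ otherwise. For integers $a\ge1$ we define
$$
g(a,\chi)=q^{f(a-1/2)}\frac{1-\xi q^{a-1}}{1-\xi q^{-a}},\qquad g(a)=g(a,1),\qquad P_a=\frac14\prod_{i=1}^{a-1}g(2i).
$$

\begin{proposition}\label{mu}
We have
$$
\mu(V)=\begin{cases}
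g(a,\chi_V)P_a&\text{if }\dim V=2a\ge2,\\
\eta(V)|2|^{1-a}P_a&\text{if }\dim V=2a-1\ge3,\\
2P_1&\text{if }\dim V=1.
\end{cases}
$$
\end{proposition}
\begin{proof}
If $\dim V=1$, only the maximal lattice contributes, and $\vol\,O(V)=2$.

\emph{Step 1: the split space of dimension $2a$.} By Lemma \ref{cval}, the lattices that contribute are $L_j=H^{a-j}\bot H^j(\varpi)$ for $0\le j\le a$. The sublattices of $L_0$ isometric to $L_j$ are the inverse images of the spaces $W^\perp$, where $W\subset L_0/\varpi L_0$ is totally singular of dimension $j$. Their number is $\qbin aj_q\prod_{i=a-j}^{a-1}(1+q^i)$. The overlattices of $L_j$ isometric to $L_0$ correspond to the maximal totally singular subspaces of $H^j/\varpi H^j$. Their number is $\prod_{i=0}^{j-1}(1+q^i)$. Computing the volume of $\{u\in O(V)\mid uL_j\subset L_0\}$ in both ways, we get
$$
\frac{\rho(L_0,L_0)}{\rho(L_j,L_j)}=\qbin aj_{q^2}\frac{1+q^a+q^j+q^{a-j}}{2(1+q^a)}.
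$$
The $q$-binomial theorem reads
$$
\sum_{j=0}^a(-1)^jq^{j(j-1)}\qbin aj_{q^2}x^j=\prod_{i=0}^{a-1}(1-q^{2i}x).
$$
Using it with $x=1,q,q^{-1}$, we obtain
\begin{equation}\label{split}
\rho(H^a,H^a)\,\mu(V)=\frac12(1-q^{a-1})\prod_{i=1}^{a-1}(1-q^{2i-1}).
\end{equation}
By \eqref{rhoH}, this says that $\mu(V)=g(a)P_a$.

\emph{Step 2: a relation between dimensions $2a$ and $2a-1$.} Let $V$ be any space of dimension $2a$, and put $\chi=\chi_V$. For $t\in K_\fp^\times$ write $V=\langle t\rangle\bot V_t$, and put $\mu(V_t)=0$ if $V$ does not represent $t$. Lemma \ref{unfold} with $r=1$ gives
\begin{equation}\label{fourier}
\sum_L\frac{c(L)}{\rho(L,L)}\int_L\psi(yQ(x))\,dx=\int_{\fo_\fp}\mu(V_t)|2t|^{a-1}\psi(yt)\,dt.
\end{equation}
Let $w$ denote the Weil index, which is a character of the Witt group (\cite{We}, \cite[\S\,1]{JL}). We have $w(V(y))=\chi(y)w(V)$ and $w(\mathcal D)=-1$. For large $|y|$, the left-hand side of \eqref{fourier} is $\mu(V)w(V)\chi(y)|y|^{-a}$.

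The function $\mu(V_t)$ depends only on the square class of $t$. Write $\mu(V_t)=\sum_\phi A_\phi\phi(t)$, summing over the characters with $\phi^2=1$. For large $|y|$, direct integration gives
$$
\int_{\fo_\fp}\phi(t)|t|^{a-1}\psi(yt)\,dt=\lambda(\phi)g(a,\phi)\phi(y)|y|^{-a}.
$$
Here $\lambda(\phi)$ is the normalized Gauss sum, which equals the Weil index of the norm form attached to $\phi$ (\cite[Lemma 1.2]{JL}). Comparing the two sides of \eqref{fourier}, we get
\begin{equation}\label{compare}
\mu(V)w(V)=|2|^{a-1}A_\chi\lambda(\chi)g(a,\chi),\qquad A_\phi\,g(a,\phi)=0\quad(\phi\ne\chi).
\end{equation}
A space of odd dimension is Witt equivalent to some $\langle u\rangle$ if $\eta=1$, and to some $\langle u\rangle\bot\mathcal D$ if $\eta=-1$. Hence, whenever $V$ represents $t$,
\begin{equation}\label{weil}
\chi(t)w(V)=w(\langle1\rangle\bot V_t(t))=\lambda(\chi)\eta(V_t).
\end{equation}

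\emph{Step 3: the case $a=1$.} If $\chi=1$, then \eqref{compare} gives $\mu(V)=0$, as required. If $\chi\ne1$, the represented $t$ are those with $\chi(t)w(V)=\lambda(\chi)$, and for them $\mu(V_t)=1/2$. Thus $A_\chi=w(V)/(4\lambda(\chi))$, and $\mu(V)=g(1,\chi)/4$.

\emph{Step 4: the case $a\ge2$.} Now every $t$ is represented, and no $g(a,\phi)$ vanishes. So $\mu(V_t)=A_\chi\chi(t)$, and \eqref{compare} and \eqref{weil} give
\begin{equation}\label{step}
\mu(V)=|2|^{a-1}g(a,\chi)\,\eta(V_t)\mu(V_t).
\end{equation}
Every space $W$ of dimension $2a-1$ occurs as $V_t$ for a space $V$ with $\chi_V=1$, and this $V$ depends only on $\eta(W)$. Hence $\mu(W)$ depends only on $\eta(W)$. If $\chi\ne1$, then $\eta(V_t)$ takes both signs by \eqref{weil}. So \eqref{step} shows that $\eta(W)\mu(W)$ is independent of $W$. By Step 1 its value is $|2|^{1-a}P_a$. Substituting this in \eqref{step} completes the proof.
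\end{proof}

\subsection{Computation of $\boldsymbol{a(\Theta_k^{(n)},T)}$}
For $0\le T\in\Lambda_n$ of rank $r$, put
$$
F^*(T)=\prod_{\fq\notin S}F_\fq(T,q^{k-r-1}),\qquad A=\zeta_K^*(1-k)\prod_{i=1}^{k-1}\zeta_K^*(1-2i)\ne0.
$$
For $r<2k$, let $Z_k^*(T)$ be $Z_k(T)$ with $\zeta_K$ and $L$ replaced by $\zeta_K^*$ and $L^*$.

\begin{theorem}\label{theta}
We have
$$
a(\Theta_k^{(n)},T)=\begin{cases}
Z_k^*(T)F^*(T)&\text{if }r<2k,\\
2^{dk+1}A^{-1}F^*(T)&\text{if $r=2k$ and $\chi_T=1$,}\\
0&\text{otherwise.}
\end{cases}
$$
The second expression is non-zero if $M_T$ is a sublattice of a member of $\mathcal L_k$.
\end{theorem}
\begin{proof}
For $L\in\mathcal L_k$, the space $V=L\otimes K$ is determined by the signs $\sigma_\fp$. By the Hasse--Minkowski classification, the signs that occur are exactly those with
\begin{equation}\label{parity}
\prod_{\fp\in S}\sigma_\fp=(-1)^{dk/2}.
\end{equation}
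Thus there are $2^{\#S-1}$ spaces $V$. The genera in each $V$ correspond to independent choices of local classes at $S$. By Proposition \ref{mu}, $\mu(V_\fp)=g(k)P_k$ for either sign. Hence Lemma \ref{cval}, \eqref{mass} and \eqref{split} give
\begin{equation}\label{total}
\sum_{L\in\mathcal L_k}\frac{c(L)}{\#O(L)}=2^{\#S-1}\cdot2^{-\#S}\cdot2^{-dk}A=2^{-dk-1}A.
\end{equation}

\emph{The case $r\ge2k$.} No member of $\mathcal L_k$ represents $M_T$ unless $r=2k$ and $\chi_T=1$. In that case, the $T$-th coefficient of the numerator of $\Theta_k^{(n)}$ is $\sum c(L)$, taken over the overlattices of $M_T$ whose class lies in $\mathcal L_k$. This sum is a product of local factors. At $\fp\in S$ the factor is $1$, by \eqref{cdef} and Lemma \ref{cval}. At $\fq\notin S$ it is the number of overlattices isometric to $H^k$, which is
$$
\frac{\rho(H^k,(M_T)_\fq)}{\rho(H^k,H^k)}=q^{-\fe_\fq/2}F_\fq(T,q^{-k})=F_\fq(T,q^{k-r-1}).
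$$
Here we used $\gamma_\fq(T,q^{-k})=\rho(H^k,H^k)$ and \eqref{locFE}. Together with \eqref{total}, this proves the assertions for $r\ge2k$.

\emph{The case $0<r<2k$.} Put $a=k-[r/2]$ and
$$
Y=C_r(k)D_T^{k-(r+1)/2}\prod_{\fq\notin S}b_\fq(T,k)\prod_{\fp\in S}|\det2T_\fp|^{k-(r+1)/2}.
$$
Multiply \eqref{FE} for $\kappa=k$ by $F^*(T)$, and remove the Euler factors at $S$. By \eqref{locFE} we obtain
$$
Z_k^*(T)F^*(T)=Y\cdot(-1)^{drk/2}\prod_{\fp\in S}\frac{R_\fp}{g(k)P_k},\qquad
R_\fp=\begin{cases}g(a,\chi_{T,\fp})P_a&(r\text{ even}),\\ \eta_\fp|2|^{1-a}P_a&(r\text{ odd}).\end{cases}
$$
On the other hand, \eqref{Siegel}, \eqref{mass} and Lemma \ref{unfold} give
$$
a(\Theta_k^{(n)},T)=Y\cdot\frac{\epsilon_r}{2^{\#S-1}}\sum_V\prod_{\fp\in S}\frac{\mu(V'_\fp)}{g(k)P_k}.
$$
Here $V'_\fp$ is the orthogonal complement of $T_\fp$ in $V_\fp$, and we read $\mu(V'_\fp)=0$ if $T_\fp$ does not embed. It remains to show, when $Y\ne0$, that
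\begin{equation}\label{goal}
\frac{\epsilon_r}{2^{\#S-1}}\sum_V\prod_{\fp\in S}\mu(V'_\fp)=(-1)^{drk/2}\prod_{\fp\in S}R_\fp.
\end{equation}

Let $r$ be even. If $a=1$ and $\chi_{T,\fp}=1$, then $\mu(V'_\fp)=0=R_\fp$. Otherwise $V'_\fp$ exists for either sign $\sigma_\fp$ and has character $\chi_{T,\fp}$, so again $\mu(V'_\fp)=R_\fp$. This gives \eqref{goal}.

Let $r\le2k-3$ be odd. Then $V'_\fp$ exists, and $\eta(V'_\fp)=\sigma_\fp\eta_\fp$. Hence $\mu(V'_\fp)=\sigma_\fp R_\fp$, and \eqref{goal} follows from \eqref{parity}.

Let $r=2k-1$. Then $V'_\fp$ exists exactly when $\sigma_\fp=\eta_\fp$, and in that case $\mu(V'_\fp)=2\sigma_\fp R_\fp$. Likewise, $Y\ne0$ forces $\eta_\fq=1$ for all $\fq\notin S$. By \eqref{recip}, the signs $\sigma_\fp=\eta_\fp$ then satisfy \eqref{parity}, so exactly one $V$ contributes. Since $\epsilon_r=1/2$, we obtain \eqref{goal}.

For $r=0$ both sides of the asserted formula are $1$.
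\end{proof}

\subsection{Computation of $\boldsymbol{a(\widetilde E_k^{(n)},T)}$}
\begin{lemma}\label{nonzero}
If $T$ has odd rank $r>2k$, then $F^*(T)\ne0$.
\end{lemma}
\begin{proof}
Put $a=r+1-k$, so that $2a\ge r+3$. Then $(M_T)_\fq$ embeds in the split space of dimension $2a$, and hence in a maximal integral lattice of that space. Such a lattice is isometric to $H^a$. Therefore $b_\fq(T,a)>0$, which implies $F_\fq(T,q^{k-r-1})\ne0$.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{main}.}
Each $F_\fq(T,X)$ has integral coefficients and constant term $1$. Hence, for large $m$ and all $0\le T\in\Lambda_n$,
\begin{equation}\label{Fcong}
\prod_\fq F_\fq(T,q^{k_m-r-1})\equiv F^*(T)\pmod{p^m}.
\end{equation}
For $r<2k$, it follows from \eqref{Eis} and Lemma \ref{unif} that $a(E_{k_m}^{(n)},T)$ tends to $Z_k^*(T)F^*(T)$ uniformly in $T$. By Theorem \ref{theta}, this proves (1).

Let $r\ge2k$, and put $j=[r/2]-k$. The same formulas give
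\begin{equation}\label{high}
a(E_{k_m}^{(n)},T)=\frac{2^{d[(r+1)/2]}A^{-1}F^*(T)+o(1)}{\prod_{i=0}^j\zeta_K(1+2i-2\vep_m)}\times
\begin{cases}L(1+j-\vep_m,\chi_T)&(r\text{ even}),\\ 1&(r\text{ odd}),\end{cases}
\end{equation}
where $o(1)$ tends to zero $p$-adically, uniformly in $T$.

If $r=2k$ and $\chi_T=1$, the definition of $e$ gives
$$
\lim_{m\to\infty}\frac{\zeta_K(1-\vep_m)}{\zeta_K(1-2\vep_m)}=\lim_{m\to\infty}\frac{L_p(1-\vep_m,1)}{L_p(1-2\vep_m,1)}=2^{1-e}.
$$
Comparison with Theorem \ref{theta} proves the formula in (2). Its right-hand side is non-zero when $T$ is the Gram matrix of a free sublattice of finite index in a member of $\mathcal L_k$. In particular, the identity $\widetilde E_k^{(n)}=\Theta_k^{(n)}$ for any $n\ge2k$ forces $e=0$, as one sees at the coefficient of $T\bot0$.

Assume now that $e=0$. Let $e_i\ge0$ be the order of $L_p(s,\omega^{-2i})$ at $s=2i+1$, for $i\ge1$. The denominator in \eqref{high} has valuation
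\begin{equation}\label{val}
(-1+e_1+\dots+e_j)\,m+O(1).
\end{equation}
Suppose that $e_1=\dots=e_j=0$, a condition which is empty for $r\le2k+1$. By Lemma \ref{unif}, the coefficients \eqref{high} then tend to zero uniformly, except for those with $r=2k$ and $\chi_T=1$. The latter tend uniformly to $a(\Theta_k^{(n)},T)$. This proves (3) and the sufficiency in (4).

Finally, let $n=2k+t$ with $t=2j+1$, and suppose that $z_3\cdots z_t=0$. Then \eqref{val} is bounded below. By Lemma \ref{nonzero}, no coefficient of rank $n$ tends to zero, whereas the corresponding coefficients of $\Theta_k^{(n)}$ vanish. This proves the necessity in (4). \qed

\section{Applications}

\subsection{Leopoldt's conjecture for quadratic extensions}
We prove Theorem B with local conditions.

\begin{theorem}\label{quad}
Assume Leopoldt's conjecture for $(K,p)$. Let $\fl\notin S$ be a prime of $K$, let $\mathcal K/K_\fl$ be a quadratic field extension, and let $\Sigma$ be a finite set of primes disjoint from $S\cup\{\fl\}$. Then there are infinitely many totally real quadratic extensions $K'/K$ such that
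\begin{itemize}
\item[{\rm(i)}] $K'\otimes_KK_\fl\cong\mathcal K$, and every prime in $\Sigma$ splits in $K'$;
\item[{\rm(ii)}] Leopoldt's conjecture holds for $(K',p)$.
\end{itemize}
\end{theorem}
\begin{proof}
It suffices to find one $K'$ for every $\Sigma$. Indeed, any finite set of quadratic extensions can be excluded by adding to $\Sigma$ an inert prime for each of them.

We take $k=2$ and $n=4$. Put $\Sigma'=\Sigma\cup\{\fl\}$. For $\fq\in\Sigma$, let $T_\fq^0$ be a Gram matrix of $H^2$. Let $T_\fl^0$ be a Gram matrix of the orthogonal sum of $H$ and the norm form of the ring of integers of $\mathcal K$. All these matrices have $\fe_\fq=0$, and hence $F_\fq=1$.

Let $\fn=\prod_{\fq\in\Sigma'}\fq^l$. Let $\mathcal C=T^0+\fn\Lambda_4$ be the coset consisting of those $T\in\Lambda_4$ for which $\delta_\fq T\equiv T_\fq^0$ modulo $\fq^l$, as quadratic forms, for all $\fq\in\Sigma'$. We take $l$ so large that these congruences imply $GL_4(\fo_\fq)$-equivalence. Every $T\ge0$ in $\mathcal C$ is then definite, and $K(\sqrt{\det T})$ is a totally real quadratic extension satisfying (i).

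Consider
$$
G_m(Z)=\sum_{0\le T\in\mathcal C}a(E_{k_m}^{(4)},T)\,{\bf e}(TZ)=N\fn^{-10}\sum_R{\bf e}(-T^0R)\,E_{k_m}^{(4)}(Z+R),
$$
where $R$ runs over $\fn^{-1}\Sym_4(\fo)/\Sym_4(\fo)$. Restrict it to $Z_v=\tau1_4$ for all $v$. This gives an elliptic modular form $f_m(\tau)$ of weight $4dk_m$ for $\Gamma(N\fn^2)$. Its level is prime to $p$, and its Fourier coefficients are finite sums of coefficients of $G_m$.

We compute the constant term of $f_m$ at the cusp $0$, that is,
$$
\alpha_m=\lim_{\tau\to i\infty}\tau^{-4dk_m}f_m(-1/\tau).
$$
The Eisenstein series converges uniformly on the relevant vertical ray, so the limit can be taken term by term. The term indexed by $R$ and $(C,D)$ involves $\det(\tau(CR+D)-C)^{-k_m}$ at each real place. It tends to zero unless $CR+D=0$, and the remaining term is $\prod_\fq\den(R)^{-k_m}$. Thus $N\fn^{10}\alpha_m$ is the product over $\fq\in\Sigma'$ of the Siegel series of $T_\fq^0$, truncated to $R\in\fq^{-l}\Sym_4(\fo_\fq)$.

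Such a truncated series is the average of the full Siegel series over the class of $T_\fq^0$ modulo $\fq^l$. The full series is constant on this class, by the choice of $l$. Therefore
$$
\alpha_m=N\fn^{-10}\prod_{\fq\in\Sigma'}\gamma_\fq(T_\fq^0,q^{-k_m}).
$$
Each $\gamma_\fq(T_\fq^0,X)$ is $(1-X)(1-q^2X^2)$ times one further factor. That factor is $1+q^2X$ for $\fq\in\Sigma$. For $\fq=\fl$ it is $1-q^2X$ or $(1-q^2X)(1+q^2X)$, according as $\mathcal K$ is unramified or ramified. At $X=q^{-k_m}$, all these factors have non-zero $p$-adic limits, except for the single factor $1-N\fl^{-\vep_m}$. Since $N\fl$ is not a root of unity,
\begin{equation}\label{order}
\ord_p(\alpha_m)=m+O(1).
\end{equation}

Suppose that $L_p(1,\chi_T)=0$ for every $T\ge0$ in $\mathcal C$. By Lemma \ref{unif}, we have $\ord_pL(1-\vep_m,\chi_T)\ge m-c_1$ for all these $T$. By Leopoldt's conjecture for $K$, we have $\ord_p\zeta_K(1-2\vep_m)=-m+O(1)$. Hence \eqref{high} shows that all Fourier coefficients of $f_m$ lie in $p^{2m-c}\ZZ_{(p)}$, with $c$ independent of $m$.

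As the level is prime to $p$, the $q$-expansion principle \cite[Corollary 1.6.2]{Ka} gives the same divisibility at every cusp. So $\ord_p(\alpha_m)\ge2m-c$, which contradicts \eqref{order} for large $m$.

Hence $L_p(1,\chi_T)\ne0$ for some $T\ge0$ in $\mathcal C$. The $p$-adic zeta function of $K'=K(\sqrt{\det T})$ is $L_p(s,1)L_p(s,\chi_T)$, and it has a pole at $s=1$. By Colmez's theorem, $K'$ satisfies (ii).
\end{proof}

\begin{corollary}\label{tower}
Assume Leopoldt's conjecture for $(K,p)$. Then there is a tower $K=K_0\subset K_1\subset\cdots$ of totally real quadratic extensions, all satisfying Leopoldt's conjecture at $p$, such that the normal closure $\widetilde K_j$ of $K_j/K$ has degree $2^{2^j-1}$ over $K$.
\end{corollary}
\begin{proof}
Suppose that $K_j$ has been constructed. Choose a prime $\fq\notin S$ of $K$ that splits completely in $\widetilde K_j$. Apply Theorem \ref{quad} to $K_j$, making one prime above $\fq$ inert and all the others split. Call the resulting field $K_{j+1}$.

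The group $\mathrm{Gal}(\widetilde K_{j+1}/\widetilde K_j)$ is a subgroup of $(\ZZ/2\ZZ)^{2^j}$, and it is stable under a transitive permutation action on the coordinates. A Frobenius element at $\fq$ is a coordinate vector in this subgroup. So the subgroup is all of $(\ZZ/2\ZZ)^{2^j}$, and the formula for the degree follows by induction.
\end{proof}

The number $2^{2^j-1}$ is the order of a Sylow $2$-subgroup of the symmetric group of degree $2^j$. So the Corollary in the Introduction follows from Brumer's theorem, Theorem \ref{main} and Corollary \ref{tower}.

\subsection{Numerical examples}
\textbf{Case $\boldsymbol{K=\QQ}$, $\boldsymbol{k=2}$.} Condition \eqref{parity} forces $\sigma_p=-1$. So $\mathcal L_2$ is the single genus of type $(1,-1)$, and $c(L)=1$. Formula \eqref{total} gives the mass $(p-1)^2/1152$. Theorem \ref{theta} gives the constants $576/(p-1)^2$ in rank $3$ and $1152/(p-1)^2$ in rank $4$, in agreement with \cite{KN}.

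\medskip\noindent
\textbf{Case $\boldsymbol{K=\QQ(\sqrt5)}$, $\boldsymbol{k=2}$, $\boldsymbol{p=2}$.} Here $q=4$ and $\sigma=1$, so three genera occur. Let $t$ be a totally positive generator of $\fd^{-1}$. From $\zeta_K(-1)=1/30$, \eqref{Siegel} and \eqref{mass} we obtain the following table.
\begin{center}
\begin{tabular}{c|ccc}
$j$&$0$&$1$&$2$\\ \hline
$c(L)$&$1$&$-1$&$16$\\
$14400\cdot\mathrm{mass}(\mathcal G)$&$1$&$25/2$&$1$\\
$a(\mathrm{genus}\,\Theta^{(1)}(\mathcal G),t)$&$120$&$24$&$0$
\end{tabular}
\end{center}
The weighted mass is $1/3200$, as predicted by \eqref{total}, and
$$
a(\Theta_2^{(1)},t)=\frac{120-300}{9/2}=-40.
$$
On the Eisenstein side we have $k_1=6$ and $k_2=10$. The values $\zeta_K(-5)=67/630$ and $\zeta_K(-9)=412751/1650$ give
\begin{align*}
a(E_6^{(1)},t)&=\frac{2520}{67}\equiv-40\pmod{2^4},\\
a(E_{10}^{(1)},t)&=\frac{6600}{412751}\equiv-40\pmod{2^5}.
\end{align*}

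\end{document}
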